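\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathbb G}
\newcommand{\W}{\mathbb W}
\newcommand{\Rd}{\,\mathrm d}
\newcommand{\IU}{\mathrm i}
\newcommand{\ep}{\epsilon}
\newcommand{\HH}{\widehat H}
\newcommand{\xx}{\mathbf x}
\newcommand{\pp}{\mathbf p}
\newcommand{\ee}{\mathbf e}
\newcommand{\bx}{\bar x}
\newcommand{\dbx}{\dot{\bar x}}
\newcommand{\JJ}{\mathcal J}
\newcommand{\rr}{\mathfrak r}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\BIGO}{\mathcal O}
\newcommand{\mrp}{\mu_{\mathrm{rp}}}
\newcommand{\kqm}{k_{\mathrm{qm}}}
\newcommand{\krp}{k_{\mathrm{rp}}}

\begin{document}

\title[Ring-polymer rates derived from quantum mechanics]{Ring-polymer reaction rates and the instanton formula derived from quantum mechanics}
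\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thermal reaction rates of tunnelling nuclei are commonly computed by ring-polymer molecular dynamics or by the instanton formula. Both approximations rest on formal arguments. This work derives them from the Schr\"odinger equation, for direct reactions over smooth barriers in any dimension. The nuclear mass $M$ tends to infinity and the inverse temperature is proportional to $M^{1/2}$, so that quantum effects enter at leading order. It is proved that the ratio of the ring-polymer rate to the exact quantum rate tends to one above the crossover temperature. Below it, where classical dynamics is wrong by an exponential factor, the exact rate is proved to satisfy the instanton formula, prefactor included. There the ring-polymer rate is correct up to an explicit constant, provided the polymer does not recross the barrier, while centroid molecular dynamics can be exponentially wrong. The proof is based on an exact representation of the quantum rate in which a Feynman--Kac path slides through a dividing surface in path space. Neither analyticity nor separability of the barrier is used.
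\end{abstract}

\maketitle

\section{Path integral approximation of canonical quantum rates}

\subsection{Introduction to the approximations}
Consider nuclei of mass $M\gg1$ on one potential energy surface, with the Hamiltonian
\[
\HH=-\frac{\ep^2}{2}\Delta+V(x),\qquad \ep:=M^{-1/2},\qquad x=(s,y)\in\R\times\R^{N-1}.
\]
The reactant channel $s\le-L$ is separated from the product channel $s\ge L$ by a barrier. Let $A(s)\in[0,1]$ be smooth, equal to $0$ in the first channel and to $1$ in the second. With $U_t:=e^{-\IU t\HH/\ep}$ and $\widehat A_t:=U_{-t}AU_t$, define at inverse temperature $\beta$
\begin{equation}\label{kqm}
\mathfrak T_{\mathrm{qm}}(t):=\tfrac12\operatorname{Tr}\Big(\big(e^{-\beta\HH/2}(\widehat A_t-\widehat A_0)\big)^2\Big),\qquad
\kqm:=\lim_{t\to\infty}\frac{\mathfrak T_{\mathrm{qm}}(t)}t .
\end{equation}
The second derivative of $\mathfrak T_{\mathrm{qm}}$ is the flux autocorrelation function of \cite{MST}. Hence $\kqm$ is the exact thermal rate constant times the reactant partition function. Path integral methods reproduce that partition function exactly, and we do not divide by it. Our results hold for every limit point in \eqref{kqm}, so existence of the limit need not be discussed.

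For fixed $\beta$, ordinary molecular dynamics approximates canonical correlation functions of a scalar potential with error $\BIGO(M^{-1})$ on bounded time intervals, see \cite{KPSS,HPSS}. Path integral methods are meant for colder systems, in which the thermal energy is comparable to a vibrational quantum. We therefore let $M\to\infty$ with
\[
b:=\beta\ep\quad\text{fixed}.
\]

\emph{Ring-polymer molecular dynamics} \cite{CM1,CM2} replaces the nuclei by a closed chain of beads. With infinitely many beads the chain is a continuous loop $\xx:\T\to\R^N$, where $\T:=\R/b\mathbb Z$. It moves according to
\begin{equation}\label{wave}
\partial_t\xx_t=\pp_t,\qquad \partial_t\pp_t=\partial_\tau^2\xx_t-\nabla V(\xx_t).
\end{equation}
The energy is $S(\xx)+\frac12\|\pp\|^2$, where $\|\cdot\|$ is the $L^2$ norm, a dot denotes $\partial_\tau$, and
\[
S(\xx):=\int_\T\big(\tfrac12|\dot\xx|^2+V(\xx)\big)\Rd\tau .
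\]
Initial data are taken from the Gibbs measure $\mrp$ of this energy at temperature $\ep$, which is defined in Section~\ref{sec_FK}. With $\bar A(\xx):=b^{-1}\int_\T A(\xx)\Rd\tau$, the ring-polymer rate is
\begin{equation}\label{krp}
\krp:=\lim_{t\to\infty}\frac1{2t}\int\big(\bar A(\xx_t)-\bar A(\xx_0)\big)^2\Rd\mrp .
\end{equation}
\emph{Centroid molecular dynamics} \cite{CV} moves only the mean value of the loop, by Newton's law in its free energy. We call the resulting rate $k_{\mathrm c}$.

Two questions are studied: what is the asymptotic value of $\kqm$, and which of the approximations reproduce it? The answers depend on the lowest pass $\bx$ of $S$ between reactant loops and product loops. Above the so-called crossover temperature, $\bx$ is a constant loop at a saddle point of $V$. Below it, $\bx$ is a nonconstant periodic solution of $\ddot x=\nabla V(x)$, the \emph{instanton}. Let $J:=-\partial_\tau^2+V''(\bx)$ have the negative eigenvalue $-\eta^2$. Under the assumptions of Theorem~\ref{thm} we prove that
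\begin{equation}\label{intro1}
\krp/\kqm\to1
\end{equation}
in the first case, and that in the second case
\begin{equation}\label{intro2}
\kqm=\frac{\|\dbx\|}{\sqrt{2\pi\ep}}\,|{\det}'J|^{-1/2}e^{-S(\bx)/\ep}\big(1+o(1)\big),\qquad
\frac{\krp}{\kqm}\to\frac{b\eta}{2\pi}.
\end{equation}
The first relation in \eqref{intro2} is the instanton formula.

\subsection{Comparison of the approximations}
Suppose first that $\bx$ is a saddle point, and let $-\eta^2,\omega_2^2,\dots,\omega_N^2$ be the eigenvalues of $V''(\bx)$. Then $\kqm$ and $\krp$ both differ from the classical harmonic transition state rate by the limiting factor
\[
\frac{b\eta/2}{\sin(b\eta/2)}\prod_{j=2}^N\frac{b\omega_j/2}{\sinh(b\omega_j/2)} .
\]
Thus \eqref{intro1} is a convergence result in a regime where the classical rate is in general wrong.

In the instanton case every reactive classical trajectory has energy at least $S(\bx)/b+c$, with $c>0$, by assumption (I) below. The classical rate is then too small by a factor that is exponential in $M^{1/2}$. The ring polymer has the right exponent and the right power of $M$, and it converges after multiplication by the computable number $2\pi/(b\eta)$. Centroid dynamics does not share this property: Proposition~\ref{prop_cmd} shows that it can be exponentially too fast.

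The results have the following limits. The potential is scalar, and the reduction from several electron states is not treated. The channels are straight, and the pass is nondegenerate, which excludes the crossover temperature itself. The second relation in \eqref{intro2} assumes that two particular solutions of \eqref{wave} leave the barrier. Without that assumption we prove it for finite correlation times, and as an upper bound for $\krp$.

\subsection{Relation to previous work}
Huang, Plech\'a\v c, Sandberg and Szepessy \cite{HPSS} estimate the error of mean-field molecular dynamics by combining a path integral for the Gibbs operator with semiclassical analysis in real time. They note that convergence proofs for centroid and ring-polymer dynamics are missing. That remark, and that combination of tools, are the starting point here. The usual support for the two methods consists of exactness for harmonic potentials, short time expansions \cite{BM} and formal reductions \cite{HA,HWMA}. A recent account is \cite{CMMR}.

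The formulas themselves are not new. The instanton rate is due to Miller \cite{Miller}, Callan and Coleman \cite{CC} and Affleck \cite{Affleck}. Its different forms are identified in \cite{Althorpe}, and Richardson \cite{Richardson} obtains it from \eqref{kqm} by formal steepest descent. The ratio $b\eta/(2\pi)$ was found by Richardson and Althorpe \cite{RA}, who compared two formal expansions. Our contribution is the proof. We know of no earlier proof of \eqref{intro1} or \eqref{intro2} for nonseparable barriers.

Rigorous results on multidimensional tunnelling mostly concern levels near the bottom of a well, see Simon \cite{Simon} and Helffer and Sj\"ostrand \cite{HS1,HS2}. Estimates for highly excited levels of analytic double wells are given by Martinez \cite{Martinez}. A thermal rate is instead carried by scattering states at an energy between the bottom and the top of the barrier, with a number of open channels that is unbounded when $N\ge2$.

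The main difficulty is cancellation: the usual flux autocorrelation function can be exponentially larger than its time integral, cf.\ \cite{VTVR}. We remove it exactly, by changing the flux operator. Dividing surfaces in path space were introduced for related purposes in \cite{RA,HA}, and sliding a window along a path is the move of reptation Monte Carlo \cite{BaMo}. The ring-polymer part of the proof is close to transition state theory for nonlinear wave equations \cite{NV,BL}.

\section{The main result and background from path integrals}

We write $\langle s\rangle=(1+s^2)^{1/2}$, and $\BIGO(\ep^\infty)$ means $\BIGO(\ep^j)$ for all $j$. The constants $c,C>0$ do not depend on $\ep$, which is always small. The first assumption describes the potential.

\smallskip\noindent\textbf{(V)} The potential $V\ge0$ is smooth, its derivatives of order two and higher are bounded, $V\ge c|y|^2-C$, and $\partial_sV=0$ for $|s|\ge L$, where $L\ge1$.

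\smallskip The second says that the lowest pass is unique and nondegenerate.

\smallskip\noindent\textbf{(I)} There is a continuous function $\xi$ on $C(\T,\R^N)$, invariant under translations of $\tau$, with $\pm\xi\ge1$ on loops contained in $\{\pm s\ge L\}$. The minimizers of $S$ on $\{\xi=0\}$ form the set $\Gamma$ of translates of one solution $\bx$ of $\ddot x=\nabla V(x)$. The operator $J=-\partial_\tau^2+V''(\bx)$ on $L^2(\T,\R^N)$ has kernel $\R\dbx$ and exactly one negative eigenvalue $-\eta^2$, which is simple. For a normalized eigenfunction $\ee$ and small $q\ne0$, the number $\xi(\bx+q\ee)$ has the sign of $q$. Either $\bx$ is constant (\emph{saddle case}), or $\bx$ is even and $\dbx$ vanishes exactly at $0$ and $b/2$ (\emph{instanton case}).

\smallskip Put $a:=b/2$, $S_*:=S(\bx)$ and $E_*:=V(\bx(0))=V(\bx(a))$. Then $S_*=bE_*+\|\dbx\|^2$. The third assumption says that the reaction is direct.

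\smallskip\noindent\textbf{(D1)} There are $E_1>S_*/b$ and $m$ such that
\[
\int_\R\|\langle s\rangle^{-m}U_t1_{\{\HH\le E_1\}}\psi\|^2\Rd t\le\ep^{-m}\|\psi\|^2\qquad\text{for all }\psi\in L^2(\R^N).
\]
\textbf{(D2)} The following two solutions of Newton's equation $\partial_t^2x=-\nabla V(x)$ satisfy $|s|\to\infty$ as $t\to\infty$: in the instanton case those that start at rest from $\bx(0)$ and $\bx(a)$, and in the saddle case the two branches of the unstable curve of $\bx$.

\smallskip The last assumption concerns only the ring polymer. By the unstable manifold theorem, \eqref{wave} has two solutions with $(\xx^\pm_t,\pp_t^\pm)=(\bx,0)\pm e^{\eta t}(\ee,\eta\ee)+\BIGO(e^{2\eta t})$ in $H^1\times L^2$ as $t\to-\infty$.

\smallskip\noindent\textbf{(E)} The $s$-components of $\xx^\pm_t$ satisfy $\min_\tau|s^\pm_t(\tau)|\to\infty$ as $t\to\infty$.

\smallskip In the saddle case (E) is the same as (D2). Section~\ref{sec_model} gives sufficient conditions for the assumptions, and examples. Determinants are normalized through the Fredholm determinant by
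\[
\det(J+\kappa):=(2\sinh\tfrac b2)^{2N}\det\big((J+\kappa)(1-\partial_\tau^2)^{-1}\big).
\]
We let ${\det}'J$ be the value of this function at $\kappa=0$ in the saddle case, and its derivative there in the instanton case.

\begin{theorem}\label{thm}
Fix $b>0$, let $\beta=bM^{1/2}$ and assume \textup{(V), (I), (D1)} and \textup{(D2)}. Define
\[
\begin{aligned}
k_*&:=\frac{\eta}{2\pi}\,|{\det}'J|^{-1/2}e^{-S_*/\ep}, &\alpha&:=1 &&\text{in the saddle case},\\
k_*&:=\frac{\|\dbx\|}{\sqrt{2\pi\ep}}\,|{\det}'J|^{-1/2}e^{-S_*/\ep},\quad &\alpha&:=\frac{b\eta}{2\pi} &&\text{in the instanton case}.
\end{aligned}
\]
Then the following holds as $M\to\infty$.
\begin{itemize}
\item[(a)] The quantum rate satisfies $\kqm/k_*\to1$.
\item[(b)] There is a set $D$ of loops, containing all loops in $\{s\ge L\}$ and none in $\{s\le-L\}$, such that for every fixed $t>0$
\[
\frac{\mrp(\xx_0\notin D,\ \xx_t\in D)}{t\,\kqm}\to\alpha .
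\]
Moreover $\limsup\krp/\kqm\le\alpha$.
\item[(c)] If \textup{(E)} holds, as it does in the saddle case, then $\krp/\kqm\to\alpha$.
\end{itemize}
\end{theorem}

\subsection{Overview and background to the proof}
The rate does not change when a time derivative is added to the flux operator. We use this freedom to replace the flux by an integral over paths on the surface $\{\xi=0\}$. Laplace's method shows that the new operator is $e^{-S_*/(2\ep)}$ times wave packets at rest at $\bx(0)$ and $\bx(a)$. The exponentially small factor is then explicit, and the real time evolution is needed only up to errors $\BIGO(\ep^\infty)$. The next three subsections collect the tools.

\subsubsection{Feynman--Kac measures}\label{sec_FK}
Let $T_u:=e^{-u\HH/\ep}$. Let $\W^u_{x,x'}$ be the law of the Brownian bridge $\gamma$ from $x$ to $x'$ on $[0,u]$, with variance parameter $\ep$, multiplied by
\[
(2\pi\ep u)^{-N/2}\exp\Big(-\frac{|x-x'|^2}{2\ep u}-\frac1\ep\int_0^uV(\gamma)\Rd\tau\Big).
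\]
Its total mass is the kernel $T_u(x,x')$. The loop measure is $\mu:=\int\W^b_{x,x}\Rd x$. Cutting a loop into the halves $\xx(\tau)$ and $\xx(-\tau)$, $0\le\tau\le a$, gives
\begin{equation}\label{halves}
\mu=\iint\W^a_{x,x'}\otimes\W^a_{x,x'}\Rd x\Rd x' .
\end{equation}

The measure $\mrp$ is the product of $\mu$ and the law of $\sqrt\ep$ times white noise. It lives on the Banach space $\mathcal B$ of pairs $(\xx,\pp)$ in which $\xx$ is continuous and $\pp$ has a continuous primitive. The norm is $\|\xx\|_\infty+\|\pp\|_*$, where $\|\pp\|_*$ is the supremum of $|\int_I\pp|$ over arcs $I$. By d'Alembert's formula the free wave flow is bounded on $\mathcal B$ for bounded times. Since $\nabla V$ is Lipschitz, \eqref{wave} has a smooth global flow on $\mathcal B$. This flow preserves $\mrp$, cf.\ \cite{Friedlander}. Indeed, if $V(\xx)$ in the energy is evaluated at a Fej\'er mean of $\xx$, then only finitely many modes interact and Liouville's theorem applies. These flows and densities converge pointwise to the true ones.

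Let $\G_{X,Y}$ and $\G$ be defined like $\W^a_{X,Y}$ and $\mu$, but with $\ep=1$ and the potential $\frac12v\cdot V''(\bx(\tau))v$. Write a path or a loop as $\bx+\sqrt\ep\,v$, with $v(0)=X$ and $v(a)=Y$. The Cameron--Martin formula gives
\begin{equation}\label{CM}
\W^a_{x,x'}=\ep^{-N/2}e^{-S_*/(2\ep)}e^{-R_\ep(v)}\,\G_{X,Y}(\mathrm dv),\qquad
\mu=e^{-S_*/\ep}e^{-R_\ep(v)}\,\G(\mathrm dv).
\end{equation}
Here $\ep R_\ep$ is the time integral of the third order Taylor remainder of $V$, so that $|R_\ep|\le C\sqrt\ep\|v\|_\infty^3$. There are no linear terms because $\ddot{\bar x}=\nabla V(\bx)$ and $\dbx(0)=\dbx(a)=0$.

For large $\kappa$ the measure $e^{-\kappa\|v\|^2/2}\G$ is Gaussian, with covariance $(J+\kappa)^{-1}$ and mass $\det(J+\kappa)^{-1/2}$. Use the orthogonal decomposition $v=q\ee+r\dbx+v_\perp$ and remove $\kappa$ mode by mode. This yields
\begin{equation}\label{modes}
\G=Z_*\,e^{\eta^2q^2/2}\Rd q\Rd r\,\mathbb P(\mathrm dv_\perp),\qquad Z_*=\frac{\eta\|\dbx\|}{2\pi}|{\det}'J|^{-1/2},
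\end{equation}
where $\mathbb P$ is the centred Gaussian probability measure with covariance $J^{-1}$ on the positive modes. In the saddle case $r$ is absent and $Z_*=\eta(2\pi)^{-1/2}|{\det}'J|^{-1/2}$.

We use two facts about a centred Gaussian vector $v$ in a separable Banach space, see \cite{Bogachev}. By Fernique's theorem, the exponential of a small multiple of its squared norm is integrable. By Schilder's theorem, $\sqrt\ep\,v$ satisfies a large deviation principle whose rate function is half the squared Cameron--Martin norm and has compact sublevel sets.

\subsubsection{The dividing surface}
For $\xx$ near $\Gamma$ let $\tau_0=\tau_0(\xx)\in\T$ minimize $\|\xx-\bx(\cdot+\tau_0)\|$, with $\tau_0=0$ in the saddle case. Put
\[
\mathsf q(\xx):=\langle\xx-\bx(\cdot+\tau_0),\ee(\cdot+\tau_0)\rangle .
\]
Both functions are smooth near $\Gamma$. The next two lemmas are proved in Section~\ref{sec_lemmas}.

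\begin{lemma}\label{lem_xi}
The function $\xi$ in \textup{(I)} can be chosen equal to $\mathsf q$ near $\Gamma$.
\end{lemma}

\begin{lemma}\label{lem_ld}
Let $\mathcal C_\ep\subset\mathcal B$ be measurable sets on which
\begin{equation}\label{anchor}
|s(0)|\le C\big(1+\|\xx-\xx(0)\|_\infty+\|\pp\|_*\big).
\end{equation}
Then $\mrp(\mathcal C_\ep)<\infty$. Suppose also that $S(\xx)+\frac12\|\pp\|^2>S_*$ at every limit of points of $\mathcal C_{\ep_n}$ with $\ep_n\to0$. Then, for each $j$,
\[
\int_{\mathcal C_\ep}\langle\xx(0)\rangle^j\Rd\mrp\le e^{-(S_*+c)/\ep}.
\]
\end{lemma}

We fix $\xi$ as in Lemma~\ref{lem_xi}. Note that \eqref{anchor} holds for all loops that meet the slab $\{|s|\le L\}$.

Let $B$ be the bilinear form of $J$. In the instanton case let $v_*\in H^1(\T)$ be the even extension of $\dbx|_{[0,a]}$. Since $J\dbx=0$, integration by parts on both halves of $\T$ gives
\begin{equation}\label{null}
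B(v_*,v)=2\Lambda(v),\qquad \Lambda(v):=\nabla V(\bx(a))\cdot v(a)-\nabla V(\bx(0))\cdot v(0).
\end{equation}
In particular $B(v_*,v_*)=0$. The two gradients are nonzero, since $\bx$ is not constant. Also $\nu:=\langle\ee,v_*\rangle\ne0$, for otherwise the even function $v_*$ would belong to the kernel of $J$, which is odd. As $-\eta^2$ is simple, it follows that $\ee$ is even. In the saddle case $\ee$ is constant, and $b\eta<2\pi$ by (I).

\subsubsection{The rate as a seminorm}
On Hilbert--Schmidt operators let $\mathcal L:=\ep^{-1}[\HH,\cdot\,]$, so that $e^{\IU t\mathcal L}K=U_{-t}KU_t$. Fix any sequence $t_n\to\infty$ and define
\[
\rr(K):=\limsup_{n\to\infty}\frac1{\sqrt{2t_n}}\Big\|\int_0^{t_n}e^{\IU t\mathcal L}K\Rd t\Big\|_\HS .
\]
No estimate below depends on the sequence. Definition \eqref{kqm} reads
\[
\kqm=\rr(K_0)^2,\qquad K_0:=T_{a/2}FT_{a/2},\qquad F:=\IU\ep^{-1}[\HH,A].
\]
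The functional $\rr$ satisfies the triangle inequality. It does not increase when $K$ is multiplied on either side by a function of $\HH$ bounded by one. If $\langle K,e^{\IU t\mathcal L}K\rangle_\HS$ is integrable, then
\begin{equation}\label{GK}
\rr(K)^2=\frac12\int_\R\langle K,e^{\IU t\mathcal L}K\rangle_\HS\Rd t .
\end{equation}

Write $K\equiv K'$ if $\rr(K-K')=0$. Clearly $\mathcal LK\equiv0$ for $K$ in the domain of $\mathcal L$. If $f$ is bounded and Lipschitz on $[0,\infty)$ and $K$ is Hilbert--Schmidt, then
\begin{equation}\label{cobound}
[f(\HH),K]\equiv0 .
\end{equation}
Indeed, left and right multiplication by $\HH$ commute, and $(f(E)-f(E'))/(E-E')$ is bounded, so the commutator lies in the range of $\mathcal L$.

Fix $E_2\in(S_*/b,E_1)$. Take smooth functions with $\chi_0^2+\chi_1^2=1$, where $\chi_0=1$ on $[0,E_2]$ and $\chi_0=0$ on $[E_1,\infty)$, and write $\chi_i$ for $\chi_i(\HH)$. By (D1) and Cauchy's inequality, for every Hilbert--Schmidt $K'$,
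\[
\Big|\int_0^t\langle K',e^{\IU t_1\mathcal L}\chi_0K\rangle_\HS\Rd t_1\Big|
\le\|\langle s\rangle^mK\|_\HS\int_0^t\|\langle s\rangle^{-m}\chi_0U_{t_1}K'\|_\HS\Rd t_1
\le\|\langle s\rangle^mK\|_\HS\sqrt{t\ep^{-m}}\,\|K'\|_\HS .
\]
Hence
\begin{equation}\label{smooth}
\rr(\chi_0K\chi_0)\le\ep^{-m/2}\|\langle s\rangle^mK\|_\HS .
\end{equation}

\section{Proof of Theorem \ref{thm}}

The proof has five steps:
\begin{itemize}
\item[Step 1.] represent the quantum rate by a flux in path space,
\item[Step 2.] reduce this flux to wave packets and propagate them,
\item[Step 3.] evaluate the resulting Gaussian integrals,
\item[Step 4.] compute the ring-polymer flux through the same surface,
\item[Step 5.] show that the ring polymer does not recross it.
\end{itemize}

\begin{proof}[Proof of the theorem]
\textbf{Step 1.} Let $\Theta$ be smooth and nondecreasing, with $\Theta=0$ on $(-\infty,-1]$ and $\Theta=1$ on $[1,\infty)$. Put $\theta:=\sqrt\ep$. For a path $\gamma$ on $[0,a]$ let $\tilde\gamma$ be its even extension to $\T$, and define
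\[
g(\gamma):=\Theta\big(\xi(\tilde\gamma)/\sqrt\ep\big),\qquad
\gamma^0(\tau):=\gamma(\min(\tau,a-\theta)),\qquad\gamma^1(\tau):=\gamma(\min(\tau+\theta,a)).
\]
The new flux operator $K$ has the kernel
\begin{equation}\label{flux}
K(x,x'):=\frac1\theta\int\big(g(\gamma^1)-g(\gamma^0)\big)\,\W^a_{x,x'}(\mathrm d\gamma).
\end{equation}
We claim that
\begin{equation}\label{exact}
K\equiv\IU K_0,\qquad\text{and hence}\qquad \kqm=\rr(K)^2 .
\end{equation}

For fixed $u>0$ the Feynman--Kac formula and (V) give $\|1_{\{|s|\le L+1\}}T_u\|_\HS\le C\ep^{-N/4}$. The operator $F$ is of first order in $\ep\partial_s$ and is supported in the slab, and $\|\HH T_u\|\le\ep/u$. Local ellipticity therefore gives, with the trace norm $\|\cdot\|_1$,
\begin{equation}\label{apriori}
\|FT_u\|_\HS\le C\ep^{-N/4},\qquad\|T_uFT_u\|_1\le C\ep^{-N/2}.
\end{equation}

Let $\sigma$ be the operator with kernel $\int g(\gamma^0)\,\W^{a-\theta}_{x,x'}(\mathrm d\gamma)$. The Markov property shows that $\theta K=[T_\theta,\sigma]$. We have $g(\gamma^0)=A(\gamma(0))$ unless $\gamma$ meets the slab. By \eqref{halves} and the first part of Lemma~\ref{lem_ld}, both with $a-\theta$ in place of $a$, the operator $\sigma-AT_{a-\theta}$ is thus Hilbert--Schmidt. Now \eqref{cobound} and Duhamel's principle give
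\[
\theta K\equiv[T_\theta,A]\,T_{a-\theta}=\IU\int_0^\theta T_uFT_{a-u}\Rd u .
\]
Since $T_uFT_{a-u}-K_0=\mathcal L\int_u^{a/2}T_{u_1}FT_{a-u_1}\Rd u_1$, this proves \eqref{exact}.

We next remove the high energies. By \eqref{cobound}, $K_0\equiv\chi_0K_0\chi_0+\chi_1K_0\chi_1$. The operator
\[
\int_0^te^{\IU t_1\mathcal L}(\chi_1K_0\chi_1)\Rd t_1=\chi_1T_{a/2}(\widehat A_t-\widehat A_0)T_{a/2}\chi_1
\]
has norm at most $e^{-aE_2/\ep}$. By \eqref{apriori} its trace norm is at most $Ct\ep^{-N/2}e^{-(a-2u)E_2/\ep}$. The product of these two norms bounds the squared Hilbert--Schmidt norm. Choosing $u$ with $(b-2u)E_2>S_*$, we obtain
\begin{equation}\label{low}
\sqrt{\kqm}=\rr(\chi_0K\chi_0)+\BIGO\big(e^{-(S_*+c)/(2\ep)}\big).
\end{equation}

\medskip\textbf{Step 2.} For $z=(x,p)$ define the unitary map
\[
\JJ_z\varphi(x'):=\ep^{-N/4}e^{\IU p\cdot(x'-x)/\ep}\varphi\big((x'-x)/\sqrt\ep\big),
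\]
and abbreviate $\JJ_0:=\JJ_{(\bx(0),0)}$ and $\JJ_a:=\JJ_{(\bx(a),0)}$. Let
\[
\ell(v):=2\int_0^a\ee\cdot v\Rd\tau .
\]
Operators are identified with their kernels, and $\mathcal S$ is the Schwartz space. The following two lemmas are proved in Section~\ref{sec_lemmas}.

\begin{lemma}[Localization of the flux]\label{lem_flux}
We have $K=e^{-S_*/(2\ep)}K_{\mathrm{loc}}+K_{\mathrm{rem}}$, where
$\|\langle s\rangle^mK_{\mathrm{rem}}\|_\HS\le e^{-(S_*+c)/(2\ep)}$. In the saddle case $K_{\mathrm{loc}}=\JJ_0\Phi_\ep\JJ_0^*$, and $\Phi_\ep$ converges in $\mathcal S(\R^{2N})$ to
\[
\Phi(X,Y)=2\ee\cdot(Y-X)\int\Theta'(\ell(v))\,\G_{X,Y}(\mathrm dv).
\]
In the instanton case $K_{\mathrm{loc}}=\ep^{-1/2}(\JJ_0\Phi_\ep\JJ_a^*+\JJ_a\check\Phi_\ep\JJ_0^*)$, and $\Phi_\ep$ converges in $\mathcal S(\R^{2N})$ to
\[
\Phi(X,Y)=\int G(\ell(v))\,\G_{X,Y}(\mathrm dv),\qquad G:=\Theta(\cdot+\nu)-\Theta .
\]
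The same holds for $\check\Phi_\ep$, with $\bx$ replaced by $\bx(\cdot+a)$.
\end{lemma}

\begin{lemma}[Real time evolution]\label{lem_time}
For $\varphi,\varphi'\in\mathcal S(\R^N)$ and $i,j\in\{0,a\}$ let
\[
f_\ep(t):=e^{\IU tE_*/\ep}\langle\JJ_i\varphi',\chi_0^2U_t\JJ_j\varphi\rangle .
\]
The following limits hold in $L^2(\R,\mathrm dt)$:
\[
\begin{aligned}
f_\ep(t)&\to\langle\varphi',e^{-\IU tH_2}\varphi\rangle,\quad H_2:=-\tfrac12\Delta+\tfrac12X\cdot V''(\bx)X, &&\text{in the saddle case},\\
f_\ep(\sqrt\ep\,t)&\to\delta_{ij}\langle\varphi',e^{-\IU t\nabla V(\bx(j))\cdot X}\varphi\rangle &&\text{in the instanton case}.
\end{aligned}
\]
The $L^2$ norms of the left hand sides are bounded, uniformly in $\ep$, by a product of Schwartz seminorms of $\varphi$ and $\varphi'$.
\end{lemma}

By \eqref{smooth} the term $K_{\mathrm{rem}}$ can be absorbed in the error of \eqref{low}. Expand $\Phi_\ep$ and $\check\Phi_\ep$ in products of Hermite functions. The coefficients converge and decay rapidly, uniformly in $\ep$. The autocorrelation of $\chi_0K_{\mathrm{loc}}\chi_0$ then becomes a sum of products of two functions of the type $f_\ep$, one of them conjugated. By Lemma~\ref{lem_time} this sum converges in $L^1(\mathrm dt)$, and we may pass to the limit term by term in \eqref{GK}. In the saddle case this gives
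\begin{equation}\label{Isad}
e^{S_*/\ep}\kqm\to\frac12\int_\R\langle\Phi,e^{\IU tH_2}\Phi e^{-\IU tH_2}\rangle_\HS\Rd t .
\end{equation}
In the instanton case the cross terms between the two packets vanish in the limit, and
\begin{equation}\label{Iinst}
\sqrt\ep\,e^{S_*/\ep}\kqm\to\tfrac12(I+\check I),\qquad I:=\int_\R\iint\Phi(X,Y)^2e^{-\IU t\Lambda}\Rd X\Rd Y\Rd t .
\end{equation}
Here $\Lambda$ is evaluated at $v(0)=X$ and $v(a)=Y$, and $\check I$ is the same integral for $\bx(\cdot+a)$.

\medskip\textbf{Step 3.} \emph{The instanton case.} Join the two paths in $\Phi^2$ into one loop $v$, as in \eqref{halves}, and use \eqref{modes}. The values of $\ell$ on the two halves of $v$ are $q\pm(\nu r+\ell(v_\perp))$. Since $\Lambda(\dbx)=0$, the integral over $r$ equals $|\nu|^{-1}(G*G)(2q)$, whatever $v_\perp$ is.

Write $v_*=\nu\ee+v_{*\perp}$. By \eqref{null} we have $\Lambda(\ee)=-\eta^2\nu/2$. Moreover $\Lambda(v_\perp)=\frac12B(v_{*\perp},v_\perp)$ is Gaussian under $\mathbb P$, and because $B(v_*,v_*)=0$ its variance is
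\[
\tfrac14B(v_{*\perp},v_{*\perp})=\tfrac14\eta^2\nu^2 .
\]
Integration over $v_\perp$ and $t$ therefore gives the factor
\[
\int_\R e^{\IU tq\eta^2\nu/2-t^2\eta^2\nu^2/8}\Rd t=\frac{2\sqrt{2\pi}}{\eta|\nu|}e^{-\eta^2q^2/2},
\]
which cancels the growing exponential in \eqref{modes}. As $\int G=\nu$, we find
\[
I=Z_*\frac{2\sqrt{2\pi}}{\eta\nu^2}\int_\R(G*G)(2q)\Rd q=\frac{\sqrt{2\pi}\,Z_*}{\eta}=\frac{\|\dbx\|}{\sqrt{2\pi}}|{\det}'J|^{-1/2}.
\]
This value is invariant under translation of $\bx$. Thus $\check I=I$, and \eqref{Iinst} proves (a).

\emph{The saddle case.} Diagonalize $V''(\bx)$. A stable direction contributes to $\Phi$ the heat kernel of a harmonic oscillator at time $a$. It therefore contributes the factor $(2\sinh(b\omega_j/2))^{-1}$ to \eqref{Isad}, and the same factor to $|{\det}'J|^{-1/2}$. We may thus take $N=1$ and $\ee=b^{-1/2}$.

Put $\vartheta:=b\eta/4<\pi/2$, $Q:=(X+Y)/2$ and $Z:=Y-X$. By Mehler's formula the mass of $\G_{X,Y}$ is
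\[
\mathcal M=\Big(\frac{\eta}{2\pi\sin2\vartheta}\Big)^{1/2}\exp\big(\eta Q^2\tan\vartheta-\tfrac14\eta Z^2\cot\vartheta\big).
\]
Under $\G_{X,Y}/\mathcal M$ the variable $\ell(v)$ is Gaussian, with mean $\sqrt b\,Q\tan\vartheta/\vartheta$ and constant variance. The expectation $h(Q)$ of $\Theta(\ell(v))$ thus increases from $0$ to $1$, and the formula for $\Phi$ becomes $\Phi=-h'(Q)\partial_Z\mathcal M$. Up to a constant of modulus one, the Weyl symbol of $\Phi$ is therefore
\[
Ph'(Q)\,\frac{e^{-2E\tan\vartheta/\eta}}{\cos\vartheta},\qquad E:=\tfrac12(P^2-\eta^2Q^2).
\]
A quadratic Hamiltonian transports Weyl symbols by its classical flow. The time integral of $Ph'(Q)$ is $\pm1$ along each of the two orbits of energy $E>0$, and it is zero if $E<0$. Hence the right hand side of \eqref{Isad} equals
\[
\frac1{2\pi}\int_0^\infty\frac{e^{-4E\tan\vartheta/\eta}}{\cos^2\vartheta}\Rd E=\frac{\eta}{2\pi}\cdot\frac1{2\sin(b\eta/2)}=\frac\eta{2\pi}|{\det}'J|^{-1/2}.
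\]
This completes the proof of (a).

\medskip\textbf{Step 4.} Let $D:=\{\xi>0\}$ and $P(t):=\mrp(\xx_0\notin D,\ \xx_t\in D)$. The function $\bar A-1_D$ vanishes on loops that avoid the slab, so it belongs to $L^2(\mu)$. We may therefore replace $\bar A$ by $1_D$ in \eqref{krp}. Time reversal, invariance of $\mrp$ and subadditivity of $P$ give
\begin{equation}\label{subadd}
\krp=\lim_{t\to\infty}P(t)/t=\inf_{t>0}P(t)/t .
\end{equation}

Fix $t>0$. If $\xi(\xx_0)\le0\le\xi(\xx_t)$, the orbit meets $\{\xi=0\}$. Its energy then exceeds $S_*$, unless it is at rest on $\Gamma$. It also meets the slab, so that \eqref{anchor} holds by d'Alembert's formula and the boundedness of $\partial_sV$. By Lemma~\ref{lem_ld} we may restrict $P(t)$ to data within a small distance $\delta$ of $\Gamma\times\{0\}$. In the instanton case, translation invariance allows the further restriction $0\le\tau_0(\xx_0)\le\sqrt\ep$, at the price of a factor $b/\sqrt\ep$.

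Write $(\xx_0,\pp_0)=(\bx,0)+\sqrt\ep\,(v,w)$ and $w_1:=\langle\ee,w\rangle$. Let $\varrho$ be the norm of $(v,w)$ in $\mathcal B$, so that $\sqrt\ep\varrho\le2\delta$. Up to errors $\BIGO(\sqrt\ep\varrho^2)$ we have
\[
\frac{\tau_0(\xx_0)}{\sqrt\ep}=r,\qquad\frac{\xi(\xx_0)}{\sqrt\ep}=q,\qquad\frac{\xi(\xx_t)}{\sqrt\ep}=q\cosh\eta t+\frac{w_1}\eta\sinh\eta t .
\]
On our event this implies $|r|\le1+C\delta\varrho$ and $\eta|q|\le|w_1|\tanh\eta t+C\delta\varrho$. Hence $\varrho\le C\varrho_\perp$, where $\varrho_\perp:=1+\|v_\perp\|_\infty+\|w\|_*$, and
\[
e^{\eta^2q^2/2-R_\ep(v)}\le\exp\big(\tfrac12w_1^2\tanh^2\eta t+C\delta\varrho_\perp^2\big).
\]
For small $\delta$ this bound is integrable over $\{\varrho\le C\varrho_\perp\}$, by Fernique's theorem and H\"older's inequality. Dominated convergence in \eqref{CM} and \eqref{modes} leaves the event
\begin{equation}\label{wedge}
0<r<1,\qquad-w_1\tanh\eta t<\eta q<0 .
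\end{equation}
The substitution $w_1=\rho\cosh u$, $\eta q=-\rho\sinh u$ gives its measure as
\[
\frac{Z_*}{\sqrt{2\pi}\,\eta}\int_0^{\eta t}\!\!\int_0^\infty e^{-\rho^2/2}\rho\Rd\rho\Rd u=\frac{Z_*t}{\sqrt{2\pi}} .
\]
Multiply by $e^{-S_*/\ep}$, and by $b/\sqrt\ep$ in the instanton case. In both cases the result is $P(t)=t\alpha k_*(1+o(1))$. With (a) and \eqref{subadd} this proves (b).

\medskip\textbf{Step 5.} Let $\mathcal E$ be the event that $\xx_j\notin D$ for all integers $j\le0$ and $\xx_j\in D$ for all integers $j\ge1$. Its images under the flow at integer times are disjoint. Hence $P(n)\ge n\mrp(\mathcal E)$ and $\krp\ge\mrp(\mathcal E)$. Fix $(v,w)$ satisfying \eqref{wedge} with $t=1$. By Fatou's lemma it suffices to show that the corresponding orbit belongs to $\mathcal E$ for small $\ep$. We treat positive times. Negative times are treated in the same way, with $\xx^-$ in place of $\xx^+$.

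The operator $J^{-1/2}\sin(tJ^{1/2}):L^2\to H^1$ has norm at most $Ce^{\eta t}$, and at most $C\langle t\rangle$ on $\ee^\perp$. Treat $V''(\bx)$ times the free wave, which is $\BIGO(\langle t\rangle)$, as a source. It follows that the linearized solution with data $(v,w)$ is, in the supremum norm,
\[
\kappa e^{\eta t}\ee+\BIGO(\langle t\rangle^3),\qquad\kappa:=\tfrac12(q+w_1/\eta)>0 .
\]
Define $t_\ep$ by $e^{-\eta t_\ep}=\kappa\sqrt\ep$, fix $T$, and let $d(t):=\ep^{-1/2}e^{-\eta t}\|\xx_t-\xx^+_{t-t_\ep}\|_\infty$. For $0\le t\le t_\ep+T$ we have $\|\xx^+_{t-t_\ep}-\bx\|_\infty\le C\sqrt\ep e^{\eta t}$. Duhamel's principle for the two solutions then gives
\[
d(t)\le C\langle t\rangle^3e^{-\eta t}+C\sqrt\ep+C\int_0^t\sqrt\ep\,e^{\eta t_1}\big(1+d(t_1)\big)d(t_1)\Rd t_1 .
\]
The weight $\sqrt\ep e^{\eta t_1}$ has a bounded integral on this interval. Gronwall's inequality and a continuity argument yield
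\begin{equation}\label{shadow}
d(t)\le C\langle t\rangle^3e^{-\eta t}+\ep^{1/3},\qquad0\le t\le t_\ep+T .
\end{equation}

The solution $\xx^+$ has energy $S_*$ and is not at rest, so it never meets $\{\xi=0\}$. Hence $\xi(\xx_t^+)\ge ce^{\eta t}$ for $t\le T$. The function $\xi$ is continuous, and it is smooth near $\Gamma$. Thus \eqref{shadow} implies $\xi(\xx_t)>0$ for $T_0\le t\le t_\ep+T$, with $T_0$ independent of $\ep$. For $1\le t\le T_0$ the same follows from the expansion in Step 4.

By (E) we can choose $T$ so that $s^+_t>L$ for all $t\ge T-b$. In this region the $s$-component solves the free wave equation. It therefore satisfies $s_{t+b}=s_t+b\bar p$, where $\bar p$ is its mean velocity, and $\bar p>0$ for $\xx^+$. By \eqref{shadow} our orbit also lies in $\{s>L\}$ during $[t_\ep+T-b,t_\ep+T]$, with positive mean velocity. It therefore stays there for ever. This gives $\mrp(\mathcal E)\ge\alpha k_*(1-o(1))$ and proves (c).
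\end{proof}

\section{Proof of Lemmas}\label{sec_lemmas}

\subsection{Proof of Lemma \ref{lem_xi}}
\begin{proof}
We show that $\xi(\xx)\mathsf q(\xx)>0$ if $\xx\notin\Gamma$ is uniformly close to $\Gamma$ and $S(\xx)\le S_*$. After a translation $\xx=\bx+q\ee+v_\perp$, with $q=\mathsf q(\xx)$. For small $q$ and $\|v_\perp\|_\infty$ the action is strictly convex in $v_\perp$. If $q=0$, its unique minimizer is $v_\perp=0$, which is excluded. Thus $q\neq0$ and $S(\bx+q\ee)<S_*$. By convexity $S\le S_*$ on the segment from $\bx+q\ee$ to $\xx$. This segment avoids $\Gamma$, so $\xi$ does not vanish on it, and $\xi(\xx)$ has the sign of $q$.

Let $\zeta\in[0,1]$ be a continuous function of the distance to $\Gamma$, equal to one near $\Gamma$ and with small support. The only zeros of $\zeta\mathsf q+(1-\zeta)\xi$ in $\{S\le S_*\}$ are the points of $\Gamma$. This function therefore satisfies (I).
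\end{proof}

\subsection{Proof of Lemma \ref{lem_ld}}
\begin{proof}
The measure $\mrp$ has the density $(2\pi\ep b)^{-N/2}e^{-\int V(\xx)/\ep}$ with respect to Lebesgue measure for $\xx(0)$ and a Gaussian law for $(\xx-\xx(0),\pp)$. Suppose that $|\xx(0)|\ge R$ with $R$ large. By \eqref{anchor} and (V), either $\|\xx-\xx(0)\|_\infty+\|\pp\|_*\ge c|\xx(0)|$, or $V\ge c|\xx(0)|^2$ along the whole loop. By Fernique's theorem this region contributes at most $e^{-cR^2/\ep}$, which also proves finiteness.

On $\{|\xx(0)|\le R\}$ the energy has compact sublevel sets in $\mathcal B$. The closures of $\bigcup_{\ep\le\ep_0}\mathcal C_\ep$ decrease, as $\ep_0\to0$, to the set of limits in the statement. For some $\ep_0$ the infimum of the energy over the closure, within $\{|\xx(0)|\le R\}$, therefore exceeds $S_*$. Since $\int V(\xx)$ is continuous and nonnegative, the claim follows from Schilder's theorem and the upper bound in Varadhan's lemma.
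\end{proof}

\subsection{Proof of Lemma \ref{lem_flux}}
\begin{proof}
Write $\gamma=\bx+\sqrt\ep\,v$ and $v(\tau)=(1-\tau/a)X+(\tau/a)Y+\omega(\tau)$, where $\omega$ vanishes at both ends. Let $\chi$ be a smooth cutoff, equal to one near $0$ and supported in a ball of small radius $\delta$. Insert into \eqref{flux} the factor
\[
\chi(\sqrt\ep X)\chi(\sqrt\ep Y)1_{\{\sqrt\ep\|\omega\|_\infty\le\delta\}} .
\]
As a function of $\gamma$ it does not depend on $\ep$, and it equals one near $\bx|_{[0,a]}$. In the instanton case add the corresponding factor for $\bx(\cdot+a)$. This defines $e^{-S_*/(2\ep)}K_{\mathrm{loc}}$.

The paths that contribute to $K_{\mathrm{rem}}$ have $g(\gamma^1)\ne g(\gamma^0)$. They meet the slab, and every limit $\gamma$ of such paths as $\ep\to0$ has $\xi(\tilde\gamma)=0$. The only even loops in $\Gamma$ are $\bx$ and $\bx(\cdot+a)$, and these have been cut out. Hence $\gamma$ has action $S(\tilde\gamma)/2>S_*/2$. By \eqref{halves},
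\[
\|\langle s\rangle^mK_{\mathrm{rem}}\|^2_\HS\le\ep^{-1}\int\langle\xx(0)\rangle^{2m}\Rd\mu,
\]
where the integral is over loops whose two halves both contribute. Lemma~\ref{lem_ld} gives the stated bound.

For $\gamma$ near $\bx$ we have $\tau_0(\tilde\gamma)=0$ by parity, so that $\xi(\tilde\gamma)=\ell(\gamma-\bx)$. Thus $g(\gamma^i)=\Theta(\ell^i_\ep(v))$ with affine functionals $\ell_\ep^i$. Since $\ee$ is smooth,
\[
\ell^0_\ep(v)=\ell(v)+\BIGO\big(\sqrt\ep(1+\|v\|_\infty)\big),\qquad
\ell^1_\ep(v)=\ell(v)+\nu+\BIGO\big(\sqrt\ep(1+\|v\|_\infty)\big),
\]
with $\nu=0$ in the saddle case. In that case, moreover,
\[
\frac{\ell^1_\ep(v)-\ell^0_\ep(v)}\theta=2\ee\cdot\Big(\frac1\theta\int_{a-\theta}^av-\frac1\theta\int_0^\theta v+v(a)-v(a-\theta)\Big)\to2\ee\cdot(Y-X).
\]
By \eqref{CM}, $K_{\mathrm{loc}}$ has the stated form. The function $\Phi_\ep$ is the $\G_{X,Y}$-integral of the cutoff times $e^{-R_\ep}\big(\Theta(\ell^1_\ep)-\Theta(\ell^0_\ep)\big)$, divided by $\theta$ in the saddle case.

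Regard this as an integral over the standard bridge $\omega$. For fixed $\omega$ the integrand is smooth in $(X,Y)$, and it converges with all derivatives to the integrand of $\Phi$. Any derivative of it, multiplied by any polynomial in $(X,Y)$, is bounded by the density of $\G_{X,Y}$ times
\begin{equation}\label{major}
C_j(1+\|v\|_\infty)^je^{C\delta\|v\|_\infty^2}1_{\{|\ell(v)|\le C\}}
\end{equation}
for some $j$. The measure $\iint\G_{X,Y}\Rd X\Rd Y$ has a decomposition like \eqref{modes}, in terms of the restriction of $J$ to even functions. That restriction is positive on $\ee^\perp$, and the coefficient of $\ee$ is $\ell(v)$. By Fernique's theorem, \eqref{major} is therefore integrable for small $\delta$. Hence all derivatives of $\Phi_\ep-\Phi$, with all polynomial weights, tend to zero in $L^1(\R^{2N})$. This is convergence in $\mathcal S$.
\end{proof}

\subsection{Proof of Lemma \ref{lem_time}}
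\begin{proof}
It suffices to treat $t\ge0$. Each estimate below uses finitely many seminorms of $\varphi$ and $\varphi'$. Put $u:=\JJ_j\varphi$ and $u':=\JJ_i\varphi'$. We have $\|(\HH-E_*)^nu'\|\le C_n\ep^{n/2}$ and $E_*<E_2$, so that $\chi_0^2u'=u'+\BIGO(\ep^\infty)$.

\emph{Bounded times.} We follow Hepp's method \cite{Hepp}. If $z_t=(x_t,p_t)$ is the classical orbit of $z$, then $U_t\JJ_z\varphi$ equals $\JJ_{z_t}\varphi_t$ up to a phase, where
\[
\IU\partial_t\varphi_t=-\tfrac12\Delta\varphi_t+\ep^{-1}\big(V(x_t+\sqrt\ep X)-V(x_t)-\sqrt\ep\,\nabla V(x_t)\cdot X\big)\varphi_t .
\]
This potential vanishes to second order at $X=0$, and its derivatives of order two and higher are bounded uniformly in $\ep$ and $z$. Commuting the equation with monomials in $X$ and $\nabla$ shows that $\varphi_t$ stays bounded in $\mathcal S$ for bounded times. Consequently
\begin{equation}\label{hepp}
|\langle\JJ_{z'}\varphi',U_t\JJ_z\varphi\rangle|\le C_{n,T}\big\langle|z'-z_t|/\sqrt\ep\big\rangle^{-n},\qquad|t|\le T .
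\end{equation}

\emph{Outgoing packets.} Call a vector $\psi$ \emph{lost} if $\int_0^\infty|\langle u',\chi_0^2U_t\psi\rangle|^2\Rd t=\BIGO(\ep^\infty)$. By (D1) this integral is at most $C\ep^{-m}\|\psi\|^2$, so vectors of norm $\BIGO(\ep^\infty)$ are lost. Let $p_s$ denote the momentum in the $s$-direction. We claim that $\JJ_z\varphi$ is lost, uniformly for $z$ in
\begin{equation}\label{out}
\{|s|\ge L+3,\ \ c\le p_s\operatorname{sign}s\le C\}.
\end{equation}
Let $s>0$, say. Up to $\BIGO(\ep^\infty)$ the packet equals $\psi:=\chi(-\IU\ep\partial_s)1_{\{s\ge L+5/2\}}\JJ_z\varphi$ for a suitable $\chi\in C_c^\infty(0,\infty)$. Let $\psi_t$ be its evolution in the potential $V(L,y)$, for which the motion in $s$ is free. Nonstationary phase gives, for some $c>0$,
\[
\|1_{\{s\le L+2+ct\}}(\ep\partial_s)^n\psi_t\|=\BIGO(\ep^\infty)\langle t\rangle^{-2},\qquad n=0,1 .
\]
Let $\zeta(s)$ increase smoothly from $0$ at $L+1$ to $1$ at $L+2$. Then $\zeta\psi_t$ solves the true Schr\"odinger equation with the source $\frac12\ep^2[\partial_s^2,\zeta]\psi_t$, whose norm has time integral $\BIGO(\ep^\infty)$. By Duhamel's principle, Minkowski's inequality and (D1), we may replace $U_t\psi$ by $\zeta\psi_t$.

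By (I) and (D2) the centre of $u'$ lies in the slab, so that $\|\zeta\chi_0^2u'\|=\BIGO(\ep^\infty)$. Also $\|\langle s\rangle^2\chi_0^2u'\|\le C$, since smooth compactly supported functions of $\HH$ preserve polynomial weights. Hence $\|\langle s\rangle\zeta\chi_0^2u'\|=\BIGO(\ep^\infty)$. As $\|\langle s\rangle^{-1}\psi_t\|\le C\langle t\rangle^{-1}$, the claim follows.

\emph{The instanton case.} Let $z_t$ start at $z_0=(\bx(j),0)$. By (D2) it reaches a set \eqref{out} at some time $T$. Thus $U_Tu$ is lost, and the times $t\ge T$ are negligible.

The orbit does not come to rest a second time, since it would then be periodic. Also $\nabla V(\bx(j))\ne0$. Finally $\bx(0)\ne\bx(a)$, for otherwise $\bx$ would have period $a$ and $\dbx(a/2)=0$. Hence $|z_t-z_0|\ge ct$ on $[0,T]$, and $z_t$ stays away from $(\bx(i),0)$ if $i\ne j$. By \eqref{hepp}, for $0\le t\le T/\sqrt\ep$, the function $f_\ep(\sqrt\ep\,t)$ is bounded by $C\langle t\rangle^{-1}$, and it is $\BIGO(\ep^\infty)$ if $i\neq j$. Since
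\[
\ep^{-1/2}\JJ_j^*(\HH-E_*)\JJ_j=\nabla V(\bx(j))\cdot X+\BIGO(\sqrt\ep)\quad\text{on }\mathcal S,
\]
Duhamel's principle gives the pointwise limit for $i=j$. Dominated convergence finishes this case.

\emph{The saddle case.} Duhamel's principle gives
\begin{equation}\label{quad}
\big\|\big(e^{\IU tE_*/\ep}\JJ_0^*U_t\JJ_0-e^{-\IU tH_2}\big)\varphi\big\|\le C\sqrt\ep\int_0^t\||X|^3e^{-\IU t_1H_2}\varphi\|\Rd t_1\le C\sqrt\ep\,e^{3\eta t}.
\end{equation}
Mehler's formula in the unstable variable gives $|\langle\varphi',e^{-\IU tH_2}\varphi\rangle|\le Ce^{-\eta t/2}$, uniformly under phase space translations of $\varphi$ and $\varphi'$. Fix a small $\delta>0$ and let $n_0$ be the least integer with $e^{-\eta n_0/2}\le\ep^{(4N+1)\delta}$. By \eqref{quad} it remains to show that $f_\ep\to0$ in $L^2(2n_0,\infty)$.

Let $\psi_z$ be the standard Gaussian packet at $z$, and put
\[
\Pi_\Omega:=(2\pi\ep)^{-N}\int_\Omega\psi_z\langle\psi_z,\cdot\rangle\Rd z .
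\]
Then $0\le\Pi_\Omega\le\Pi_{\R^{2N}}=1$. Let $\rho:=\ep^{1/2-\delta}$. By \eqref{hepp} and Schur's test, $U_1\Pi_\Omega=\Pi_{\Omega'}U_1\Pi_\Omega+\BIGO(\ep^\infty)$, where $\Omega'$ is the $\rho$-neighbourhood of the image of $\Omega$ under the classical time one map. For $n=\BIGO(|\log\ep|)$ the vector $U_nu$ is therefore carried, up to $\BIGO(\ep^\infty)$, by $\rho$-pseudo-orbits of this map that start within $\rho$ of $(\bx,0)$.

Near $(\bx,0)$ choose coordinates $(\lambda,\lambda')\in\R\times\R^{2N-1}$ in which the unstable curve is $\{\lambda'=0\}$. We can arrange that the linearized map multiplies $\lambda$ by $e^\eta$ and does not increase $|\lambda'|$. Along a pseudo-orbit,
\[
\lambda_{n+1}=e^\eta\lambda_n+\BIGO(\lambda_n^2+|\lambda_n'|^2+\rho),\qquad
|\lambda'_{n+1}|\le(1+C|\lambda_n|+C|\lambda_n'|)|\lambda'_n|+C\rho .
\]
As long as $|\lambda_n|$ is below a small constant, induction shows that $|\lambda_n'|\le C(n+1)\rho$, and that $|\lambda_n|$ grows geometrically once it exceeds $\ep^{1/2-2\delta}$. Let $\Omega_0$ be the box $\{|\lambda|,|\lambda'|\le\ep^{1/2-2\delta}\}$. A pseudo-orbit that leaves $\Omega_0$ thus follows the unstable curve. By (D2) it does not return, and it lies in a set \eqref{out} after $\BIGO(|\log\ep|)$ further steps.

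Put $\Pi:=\Pi_{\Omega_0}$ and $u_n:=\Pi U_nu$. For $n=\BIGO(|\log\ep|)$ we conclude that $U_nu-u_n$ is lost, and that
\[
u_{n+2n_0}=\Pi U_{n_0}\Pi U_{n_0}u_n+\BIGO(\ep^\infty).
\]
The box has volume $\BIGO(\ep^{N-4N\delta})$. For $\varphi=\JJ_0^*\psi_z$ with $z\in\Omega_0$, the last constant in \eqref{quad} is $\BIGO(\ep^{-6\delta})$. Schur's test gives, for small $\delta$,
\[
\|\Pi U_{n_0}\Pi\|\le C\ep^{-4N\delta}\big(e^{-\eta n_0/2}+\ep^{1/2-6\delta}e^{3\eta n_0}\big)\le C\ep^\delta .
\]
Fix an integer $k$ with $2k\delta>m$. Then $\|u_n\|\le C\ep^\delta$ for $2n_0\le n\le2kn_0$, and $\|u_{2kn_0}\|\le C\ep^{k\delta}$. Use the first bound on each interval $[n,n+1]$, and the second together with (D1) for $t\ge2kn_0$. This gives
\[
\int_{2n_0}^\infty|f_\ep|^2\Rd t\le C\ep^{2\delta}|\log\ep|+C\ep^{2k\delta-m}\to0 .\qedhere
\]
\end{proof}

\section{Model problems}\label{sec_model}

\subsection{Repulsive barriers}
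Let $E_{\mathrm b}:=\min_yV(0,y)$. For $E<E_{\mathrm b}$ let $d(E)$ be the Agmon distance between the two sets $\{V\le E,\ \pm s>0\}$. This is the infimum of $\int\sqrt{2(V-E)_+}\,|\mathrm dx|$ over curves that join them, and it is infinite if one set is empty. Put $d(E_{\mathrm b}):=0$.

\begin{lemma}\label{lem_model}
Assume \textup{(V)}, that $s\partial_sV\le0$ everywhere, and that $s\partial_sV\le-c$ for all $s$ in some interval $I_0$ and all $y$. Then \textup{(D1)} holds for every $E_1$. Suppose further that $bE+2d(E)$ has a unique minimizer $E_*\le E_{\mathrm b}$. Then \textup{(I)} and \textup{(D2)} hold in each of the following cases.
\begin{itemize}
\item[(i)] $E_*=E_{\mathrm b}$, the function $V(0,\cdot)$ has a unique and nondegenerate minimum, and there $-(2\pi/b)^2<\partial_s^2V<0$.
\item[(ii)] $E_*<E_{\mathrm b}$, and exactly one curve with interior in $\{V>E_*\}$ attains $d(E_*)$. It is traced in time $b/2$ by a solution $\bx$ of $\ddot x=\nabla V(x)$ that is at rest at both ends. Moreover $\dim\ker J=1$, and $\partial_sV\ne0$ at the ends.
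\end{itemize}
\end{lemma}

\begin{proof}
For (D1) we use a positive commutator, in the manner of Lavine \cite{Lavine}. Let $R:=2L$, $w:=\langle s/R\rangle^{-1}$, $\phi:=R\arctan(s/R)$ and $\widehat B:=-\frac{\IU\ep}2(\phi\,\partial_s+\partial_s\phi)$. With $v:=w\psi$, integration by parts gives
\[
\langle\psi,\IU\ep^{-1}[\HH,\widehat B]\psi\rangle=\ep^2\int\big(|\partial_sv|^2+\tfrac12(\log w)''|v|^2\big)\Rd x-\int\phi\,\partial_sV\,|\psi|^2\Rd x .
\]
We have $(\log w)''\ge-R^{-2}1_{\{|s|<R\}}$. Let $s_0\in I_0\subset[-L,L]$. From $|v(s)|^2\le\frac32|v(s)-v(s_0)|^2+3|v(s_0)|^2$ we get, for each $y$,
\[
\frac1{2R^2}\int_{-R}^R|v|^2\Rd s\le\frac{27}{32}\int_\R|\partial_sv|^2\Rd s+\frac3R|v(s_0)|^2 .
\]
After averaging over $s_0$, the last term is absorbed by the potential term when $\ep$ is small. Hardy's inequality then gives $\IU\ep^{-1}[\HH,\widehat B]\ge c\ep^2\langle s\rangle^{-4}$. The operator $\widehat B$ is bounded on $\{\HH\le E_1\}$, so integration in time proves (D1) with $m=3$.

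For (D2), note that $|s|$ is convex along a classical trajectory while $s\ne0$. It starts to increase along the trajectories in question. In case (i) this is because $\partial_sV(0,y)=0$ for all $y$, so that the unstable direction is the $s$-direction.

For (I) let $m_\pm(\xx)$ be the minimum of $E_{\mathrm b}$ and the values of $V$ on the part of the loop where $\pm s\ge0$. These functions are continuous. Define
\[
\xi:=m_--m_++(\min_\tau s)_+-(-\max_\tau s)_+ .
\]
A loop with $\xi=0$ meets $\{s=0\}$ and has $m_-=m_+=:E$. Since $\frac12|\dot\xx|^2+V-E\ge\sqrt{2(V-E)}\,|\dot\xx|$, it satisfies $S\ge bE+2d(E)$. To attain the minimum of the right hand side it must have $E=E_*$ and $|\dot\xx|^2=2(V-E_*)$. In case (i) it is then the constant loop at the saddle point, and the remaining conditions in (I) are immediate.

In case (ii) it contains the minimizing curve twice, and each passage takes time $b/2$. It is thus a translate of $\bx$. Let $\bx(0)$ be the end with $s<0$. Then $\xi(\bx+v)=-\Lambda(v)+o(\|v\|_\infty)$. Minimality implies that $B\ge0$ on $\ker\Lambda$. Hence $J$ has at most one negative eigenvalue, and $\Lambda$ does not vanish on its eigenfunction. There is one, because $B(v_*,v_*)=0$ and $B(v_*,\cdot)\ne0$ by \eqref{null}.
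\end{proof}

The lemma allows curved tunnelling paths. For an explicit nonseparable family in any dimension, take
\[
V(s,y)=V_0(s)\big(1+V_1(y)\big)+|y|^2 .
\]
Here $V_0\ge0$ is smooth, $V_0'=0$ for $|s|\ge L$, $sV_0'<0$ for $0<|s|<L$, and $V_0''(0)<0$. The function $V_1\ge V_1(0)=0$ is bounded together with all its derivatives. The minimizing curves lie on the $s$-axis, and the transverse part of $J$ is positive. The function $-2d'(E)$ is the period of oscillation in the potential $-V_0$. It tends to $2\pi|V_0''(0)|^{-1/2}$ at $E_{\mathrm b}$ and to infinity at $\max V_0(\pm L)$.

The concave function $b\mapsto\min_E(bE+2d(E))$ is differentiable outside a countable set, and where it is differentiable $E_*$ is unique. By Sard's theorem almost every $b$ is a regular value of the period, which means that $\dim\ker J=1$. Thus Theorem~\ref{thm} applies to this family for almost every $b>0$.

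The last paragraph of Step 5 shows that (E) is an open condition, which can be checked on a finite time interval. The solutions $\xx^\pm$ depend continuously on $b$ and $\bx$. Hence (E) also holds for the small instantons that bifurcate from the saddle point at $b=2\pi|V_0''(0)|^{-1/2}$.

\subsection{Centroid molecular dynamics}
Let $N=1$, and let $\rho_{\mathrm c}$ be the density of the centroid $b^{-1}\int\xx\Rd\tau$ under $\mu$. Centroid dynamics is Newtonian motion in the potential $-\beta^{-1}\log\rho_{\mathrm c}$. A trajectory reacts when its energy exceeds the top of this potential, so that $k_{\mathrm c}=(2\pi\beta)^{-1/2}\inf\rho_{\mathrm c}$. The difficulty of centroid theory with asymmetric barriers is known from formal and numerical work, see \cite{MT,RA}. Theorem~\ref{thm} turns it into a proof of nonconvergence.

\begin{proposition}\label{prop_cmd}
Let $N=1$ and $V(-L)>V(L)$. If $b$ is large enough and the assumptions of Theorem~\ref{thm} hold, then $k_{\mathrm c}/\kqm\ge e^{cM^{1/2}}$ for large $M$.
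\end{proposition}

\begin{proof}
Let $\xx$ be a smooth loop with centroid $s_0$. The Cameron--Martin formula, Jensen's inequality and the bound on $V''$ give
\[
\rho_{\mathrm c}(s_0)\ge c\,\ep^{-1/2}e^{-S(\xx)/\ep}.
\]
If $|s_0|\ge L$, the constant loop has $S\le bV(-L)$. If $|s_0|<L$, take $\xx=s_0+R\cos(2\pi\tau/b)$. Choose $R$, independent of $b$ and $s_0$, so large that the mean of $V(\xx)$ is at most $V(-L)-c_0$ with $c_0>0$. For large $b$,
\[
S(\xx)\le\pi^2R^2/b+b\big(V(-L)-c_0\big)\le bV(-L).
\]
Hence $k_{\mathrm c}\ge ce^{-bV(-L)/\ep}$. On the other hand, one of the trajectories in (D2) goes to $-\infty$, so that $S_*\ge bE_*>bV(-L)$. The claim now follows from Theorem~\ref{thm}(a).
\end{proof}

\end{document}
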